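\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[headings]{fullpage}
\usepackage{hyperref}
\newcommand{\PP}{\mathbb P}
\newcommand{\CC}{\mathbb C}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\OO}{\mathcal O}
\newcommand{\Gm}{\mathbb G_{\mathrm m}}
\newcommand{\reg}{\mathrm{reg}}
\newcommand{\val}{\operatorname{val}}
\newcommand{\Proj}{\operatorname{Proj}}
\newcommand{\Spec}{\operatorname{Spec}}
\theoremstyle{definition}
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\newtheorem{applem}{Lemma}[section]
\newtheorem{innercustomthm}{Theorem}
\newenvironment{customthm}[1]{\renewcommand\theinnercustomthm{#1}\innercustomthm}{\endinnercustomthm}

\begin{document}
\title{Rational curves on ample divisors and Calabi--Yau hypersurfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

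\begin{abstract}
We prove that a smooth anticanonical divisor of dimension at least three in a Fano manifold contains rational curves, that these sweep out a locus of codimension at most two, and that their classes span its second rational homology. This follows from a sharp numerical criterion for an ample divisor in a uniruled variety to contain a rational curve, which we obtain from a strict Hodge index inequality on a space of two-pointed quasimaps. Finally, we show that every Calabi--Yau manifold which is an anticanonical divisor in a rationally connected manifold contains a rational curve.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{The existence problem for rational curves}
We work over $\CC$. By a \emph{Calabi--Yau manifold} we mean a connected projective manifold of positive dimension, with trivial canonical bundle and finite fundamental group. A long-standing conjecture predicts that every such manifold contains a rational curve. For surfaces this is the theorem of Bogomolov and Mumford \cite{MM}. For threefolds it is known when the Picard number is large, or in the presence of suitable nef divisors \cite{Wi,Pe,HW,Og}. In arbitrary dimension it is known for manifolds fibred in curves of genus one \cite{DFM}.

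The basic construction of a Calabi--Yau manifold is as an anticanonical divisor $Y$ in a Fano manifold $X$. When $X$ has Picard number one and $\dim Y\geq 3$, the Lefschetz theorem shows that $Y$ has Picard number one as well, and none of the above results applies. For particular $X$ one finds curves by computation: there are lines on hypersurfaces \cite{BV}, and mirror formulae determine genus zero Gromov--Witten invariants of $Y$ from those of $X$ \cite{Gi,Ga}. These formulae do not say that the invariants are nonzero, and to our knowledge the conjecture has remained open for a general Fano manifold $X$.

\subsection{Results}
We prove the conjecture for anticanonical divisors, with no assumption on the Picard number, the index or the anticanonical linear system of the ambient Fano manifold.

\subsubsection{Rational curves on ample divisors}
The main theorem is not specific to the Calabi--Yau condition. A nonconstant map $f\colon\PP^1\to X_\reg$ is \emph{free} if $f^*T_X$ is globally generated.

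\begin{customthm}{A}[\textbf{Theorem \ref{main}}]\label{thmA}
Let $X$ be a normal projective variety of dimension $n$ and let $Y$ be an effective Weil divisor which is $\QQ$-Cartier and ample. Suppose that there is a free curve $f\colon\PP^1\to X_\reg$ such that
\[ c:=\max\{0,(K_X+Y)\cdot f\}\leq n-4. \]
Then $Y$ contains rational curves, and they sweep out a locus of dimension at least $n-3-c$.
\end{customthm}

\noindent For $X=\PP^n$ the hypothesis is the classical bound $\deg Y\leq 2n-3$ for the existence of lines. Both the hypothesis and the conclusion are sharp (Remark \ref{sharp}).

\subsubsection{Application 1: Fano ambient spaces}
For an anticanonical divisor we have $c=0$, whichever free curve we choose.

\begin{customthm}{B}[\textbf{Theorem \ref{fano}}]\label{thmB}
Let $X$ be a klt Fano variety of dimension at least $4$ and let $Y\in|-K_X|$. Then the rational curves in $Y$ sweep out a locus of codimension at most $2$ in $Y$. If $X$ is smooth, their classes span $\mathrm H_2(Y,\QQ)$.
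\end{customthm}

\subsubsection{Application 2: rationally connected ambient spaces}
Allowing singularities in Theorem \ref{thmB} lets us use the minimal model program, and so remove the ampleness assumption.

\begin{customthm}{C}[\textbf{Theorem \ref{rc}}]\label{thmC}
A Calabi--Yau manifold which is an anticanonical divisor in a rationally connected projective manifold contains a rational curve.
\end{customthm}

\noindent Theorem \ref{thmC} and the singular case of Theorem \ref{thmB} use the existence of free curves in the smooth locus of a klt Fano variety, proved in the recent preprints of Z.~Xu \cite{Xu} and Chen--Tseng \cite{CT}. Theorem \ref{thmA} and the smooth case of Theorem \ref{thmB} do not depend on these.

\subsection{Plan of the paper}
In \S\ref{sec:quasimaps} we compactify the deformations of $f$, with two marked points, to a projective variety $M$ of quasimaps. We then cut out a locus $Z\subseteq M$ by imposing one equation for each order of contact with $Y$. This technique is due to Gathmann \cite{Ga}. It was carried over to quasimaps by Battistella and Nabijou \cite{BN}, who exploit, as we do, the absence of rational tails. At every point of $Z$, the two markings either have the same image or are joined by rational curves in $Y$.

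The locus $Z$ is always nonempty, since it contains constant quasimaps with basepoints. The problem is to show that it contains anything else. The equations of $Z$ define a class $\Pi$ of dimension $e=n-2-c$, and the markings define two nef divisor classes $h_0$ and $h_\infty$. In \S\ref{sec:concavity} we prove:

\begin{customthm}{D}[\textbf{Theorem \ref{concave}}]
The numbers $v_i=h_0^i\,h_\infty^{e-i}\cdot\Pi$ are positive, and $v_i^2>v_{i-1}v_{i+1}$ for $0<i<e$.
\end{customthm}

\noindent The weak inequalities are those of Khovanskii and Teissier; the content is that they are strict. Constant quasimaps contribute equally to all the $v_i$, so Theorem \ref{thmA} follows.

In \S\ref{sec:CY} we deduce Theorems \ref{thmB} and \ref{thmC}. Appendix \ref{app} records the forms of the Bertini and Hodge index theorems that we need.

\subsection{Future directions}
We do not prove the conjecture for an arbitrary Calabi--Yau manifold, since the argument needs a uniruled ambient space. Nor do we show that the rational curves in $Y$ have unbounded degree. Theorem \ref{thmA} applies to free curves of arbitrarily large degree, but the curves it produces are components of degenerations, and we have no lower bound on their degrees.

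\subsection{Table of notation}
The following objects are introduced in \S\S\ref{sec:quasimaps}--\ref{sec:concavity}.\medskip

\begin{tabular}{r p{0.75\linewidth}}
$m$, $\kappa$, $c$ & the integers $Y\cdot f$, $(K_X+Y)\cdot f$ and $\max\{0,\kappa\}$\\
$L$, $d$ & a very ample bundle $\OO_X(rY)$, and its degree $rm$ on $f$\\
$H$ & the space of free deformations of $f$; see \S\ref{setup}\\
$\varphi_k\colon M\to P_k$ & the quasimap space and its maps to GIT quotients; see \S\ref{definition}\\
$M^\circ$, $\mu$ & the locus of quasimaps with irreducible source, and $\dim M$\\
$\rho_k$, $Z$ & the contact divisor classes and the contact locus; see \S\ref{contact}\\
$\Gamma$ & the test curve; see \S\ref{basic}\\
$\Pi$, $e$ & the contact class and its dimension; see \S\ref{class}
\end{tabular}

\section{Two-pointed quasimaps}\label{sec:quasimaps}
A stable quasimap of genus zero with two markings has a chain of projective lines as its source \cite{MOP,CK}. We only need a coarse model of the moduli space, which we construct directly as a limit of GIT quotients, in the manner of \cite{KSZ}.

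\subsection{Setup}\label{setup}
Throughout \S\S\ref{sec:quasimaps}--\ref{sec:concavity}, let $X$, $Y$ and $f$ be as in Theorem \ref{thmA}. Put
\[ m=Y\cdot f,\qquad \kappa=(K_X+Y)\cdot f,\qquad c=\max\{0,\kappa\}. \]
These are integers because $f$ maps to the smooth locus, and $m\geq1$. Choose $r\geq2$ such that $L=\OO_X(rY)$ is a very ample line bundle, and set $d=rm$. We obtain an embedding $X\subseteq\PP(V)$ and a linear form $\sigma$ on $V$ which cuts out $rY$.

Let $H$ be the connected component containing $f$ of the space of free maps $\PP^1\to X_\reg$. We use the following standard facts \cite[II.3.5, II.3.7]{Ko}. The space $H$ is smooth of dimension $n+m-\kappa$ and is preserved by reparametrisation. Evaluation at any point of $\PP^1$ is a dominant map $H\to X$. A general member of $H$ avoids any given closed subset of codimension at least two.

\subsection{Definition of the moduli space}\label{definition}
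A member of $H$ is given, uniquely up to a scalar, by a polynomial
\[ u(t)=u_0+u_1t+\cdots+u_dt^d,\qquad u_j\in V, \]
with $u_0\neq0$ and $u_d\neq0$. The group $\Gm$ acts on the projective space of all nonzero polynomials of degree at most $d$ by rescaling $t$. Give the coordinates of $u_j$ degree $1$ and weight $j$, and let $A_{a,w}$ be the space of polynomial functions of degree $a$ and weight $w$. For $0\leq k\leq d$ we have a GIT quotient
\[ P_k=\Proj\bigoplus_{a\geq0}A_{a,ak}. \]
Suppose that the first and last nonzero coefficients of $u$ are $u_i$ and $u_j$. Then $u$ is semistable for the $k$-th quotient if and only if $i\leq k\leq j$, and stable if and only if $i<k<j$. Both $P_0$ and $P_d$ are copies of $\PP(V)$, with quotient maps $u\mapsto[u_0]$ and $u\mapsto[u_d]$.

The polynomials with $u_0\neq0$ and $u_d\neq0$ are therefore stable for all $0<k<d$. Let $Q^\circ$ be their geometric quotient. It maps to every $P_k$, and for $0<k<d$ this map is an open embedding. Note that $u(t)$ is allowed to vanish at points $t\neq0,\infty$; these are the \emph{basepoints}.

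\begin{dfn}
The \emph{quasimap space} $M$ is the closure of the image of $H$ in $P_0\times\cdots\times P_d$. We write $\varphi_k\colon M\to P_k$ for the projections, and put $M^\circ=M\cap Q^\circ$.
\end{dfn}

Thus $M$ is an irreducible projective variety of dimension
\[ \mu=n+m-\kappa-1. \]
The maps $\varphi_0$ and $\varphi_d$ are the evaluations at $0$ and $\infty$, and each maps $M$ onto $X$.

\begin{lem}\label{interior}
For $0<k<d$ we have $\varphi_k^{-1}(Q^\circ)=M^\circ$, and $\varphi_k$ restricts to an embedding of $M^\circ$.
\end{lem}
\begin{proof}
The image of $Q^\circ$ in $Q^\circ\times\prod_{l\neq k}P_l$ is the graph of a morphism, so it is closed. It contains the image of $H$, and hence all of $\varphi_k^{-1}(Q^\circ)$.
\end{proof}

\subsection{The contact locus}\label{contact}
The coefficient $\sigma(u_k)$ of $t^k$ in $\sigma(u(t))$ belongs to $A_{1,k}$. A power $\sigma(u_k)^a$ is thus a section of a very ample line bundle $\OO(a)$ on $P_k$. Let $T_k\subseteq P_k$ be its zero set and define the nef class
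\[ \rho_k=\tfrac1a\,\varphi_k^*c_1(\OO(a)). \]
We write $h_0=\rho_0$ and $h_\infty=\rho_d$; these are the pull-backs of $L$ along the two evaluations. We call the remaining $\rho_k$ the \emph{interior classes}.

Contact orders with $rY$ are multiples of $r$, so only every $r$-th coefficient needs to be imposed.

\begin{dfn}
The \emph{contact locus} is the subset of $M$ cut out by the following $m+1$ equations:
\[ Z=\varphi_0^{-1}(T_0)\cap\varphi_r^{-1}(T_r)\cap\varphi_{2r}^{-1}(T_{2r})\cap\cdots\cap\varphi_d^{-1}(T_d). \]
\end{dfn}

\begin{lem}[Geometric description]\label{chain}
Let $z\in Z$. Then the points $\varphi_0(z)$ and $\varphi_d(z)$ lie in $Y$. Either they coincide, or they are joined by a chain of rational curves in $Y$ of total $L$-degree at most $d$.
\end{lem}
\begin{proof}
Let $K$ be the algebraically closed field of Puiseux series in a variable $s$. Choose a $K$-point of $H$ whose image in $M$ specialises to $z$, and represent it by a polynomial $u(t)$. The corresponding map lands in the smooth locus, where $Y$ is Cartier. Hence $\sigma(u(t))$ either is zero or has all its roots of multiplicity divisible by $r$. In both cases it is an $r$-th power in $K[t]$.

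Let $\val(u_j)$ be the least valuation of a coordinate of $u_j$. Let $\nu\colon[0,d]\to\mathbb R$ be the Newton polygon of $u$, that is, the largest convex function with $\nu(j)\leq\val(u_j)$ for all $j$. Consider a maximal interval $[i,j]$ on which $\nu$ is affine. Replacing $u(t)$ by $s^\alpha u(s^\beta t)$ for suitable $\alpha,\beta\in\QQ$, we may assume that $\nu$ vanishes on $[i,j]$ and is positive elsewhere. This changes neither the image of $u$ in $M(K)$ nor the fact that $\sigma(u)$ is an $r$-th power. Now $u$ has integral coefficients, with reduction
\[ \bar u(t)=\bar u_it^i+\cdots+\bar u_jt^j,\qquad \bar u_i\neq0,\quad\bar u_j\neq0. \]
For $i\leq k\leq j$ the polynomial $\bar u$ is semistable for the $k$-th quotient, so its image in $P_k$ is $\varphi_k(z)$.

By Gauss's lemma, $\sigma(\bar u)$ is an $r$-th power in $\CC[t]$. If it were nonzero, its lowest term would be $\sigma(\bar u_k)t^k$ for some $k\in[i,j]$ divisible by $r$. This would contradict $\varphi_k(z)\in T_k$. Hence $\sigma(\bar u)=0$.

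The polynomial $\bar u$ also satisfies the equations of $X$. After removing common factors, it therefore defines a morphism $\PP^1\to Y$ of degree at most $j-i$, possibly constant, which sends $0$ to $[\bar u_i]$ and $\infty$ to $[\bar u_j]$. These two points are the specialisations of $[u_i]$ and $[u_j]$ in $\PP(V)$, so they do not depend on the rescaling. The morphisms attached to the successive edges of $\nu$ thus form a chain from $\varphi_0(z)$ to $\varphi_d(z)$.
\end{proof}

\subsection{Basic properties of the moduli space}\label{basic}
We have no control over the boundary $M\setminus M^\circ$, which involves non-free curves. The following construction lets us avoid it. When one marking moves into the other, a quasimap acquires a basepoint but its source does not break.

\begin{lem}\label{test}
\begin{enumerate}
\item[(i)] For every $x\in X$ there is a point $z\in M^\circ$ with $\varphi_0(z)=\varphi_d(z)=x$.
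\item[(ii)] There is a complete irreducible curve $\Gamma\subseteq M^\circ$ with $h_0\cdot\Gamma=0$ and $h_\infty\cdot\Gamma>0$, such that every fibre of $\varphi_0$ or $\varphi_d$ which meets $\Gamma$ has dimension at most $\mu-n$. Moreover $(\varphi_d)_*\Gamma$ is numerically a positive multiple of $f_*[\PP^1]$.
\end{enumerate}
\end{lem}
\begin{proof}
Take a member $g$ of $H$, represented by $u(t)$. For $(a,b)\neq(0,0)$ consider the polynomial
\[ u_{a,b}(t)=\sum_{j=0}^d u_j\,(at)^j(1+bt)^{d-j}. \]
Its constant term is $u_0$. Its coefficient of $t^d$ is $\sum_ju_ja^jb^{d-j}$, which is nonzero because $g$ has no basepoints. Rescaling $t$ has the same effect as rescaling $(a,b)$. We thus obtain a morphism $\gamma_g\colon\PP^1\to Q^\circ$ with
\[ \varphi_0\circ\gamma_g\equiv g(0),\qquad\varphi_d\circ\gamma_g=g. \]
For $a\neq0$ the polynomial $u_{a,b}$ represents a reparametrisation of $g$. Hence $\gamma_g$ factors through $M^\circ$.

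For (i), consider the morphism $X\to Q^\circ$ which sends $[v]$ to $(1+t)^dv$. It sends $g(0)$ to $\gamma_g(0:1)\in M^\circ$. The points $g(0)$ are dense in $X$, so the whole image lies in $M^\circ$.

For (ii), note that the closed subset of $X$ over which $\varphi_0$ or $\varphi_d$ has a fibre of dimension greater than $\mu-n$ has codimension at least two, because $M$ is irreducible. Choose $g$ avoiding this subset, and let $\Gamma$ be the image of $\gamma_g$.
\end{proof}

\section{Strict log-concavity}\label{sec:concavity}

\subsection{The contact class}\label{class}
We define the \emph{contact class} to be
\[ \Pi=\rho_0\,\rho_r\,\rho_{2r}\cdots\rho_d\cdot\rho_1^{\,c-\kappa}\cap[M]. \]
The last factor is only present when $\kappa<0$. The product contains $h_0$ and $h_\infty$ once each, and all its other factors are interior. Its dimension is
\[ e=\mu-(m+1)-(c-\kappa)=n-2-c, \]
and the hypothesis of Theorem \ref{thmA} gives $2\leq e\leq n-2$. Intersecting with the sections that define $Z$, as in \cite[\S2.3]{Fu}, shows that $\Pi$ is represented by a $\QQ$-cycle supported on $Z$. Put
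\[ v_i=h_0^i\,h_\infty^{e-i}\cdot\Pi\qquad(0\leq i\leq e). \]

\begin{lem}\label{positive}
Each $v_i$ is positive.
\end{lem}
\begin{proof}
Let $A$ and $A'$ be general linear sections of $X$, of codimensions $i+1$ and $e-i+1$. The class $h_0^{i+1}h_\infty^{e-i+1}\cap[M]$ is represented by an effective cycle whose support is all of $\varphi_0^{-1}(A)\cap\varphi_d^{-1}(A')$. The number $v_i$ is the degree of a product of interior classes on this cycle. These classes are nef, so every component contributes non-negatively.

Since $e+2\leq n$, the sections $A$ and $A'$ meet. By Lemma \ref{test}(i), some component $W$ of the cycle meets $M^\circ$. By Lemma \ref{interior} every interior class is big on $W$. A top-degree product of nef and big classes is positive \cite[Theorem 1.6.1]{La}, so $W$ contributes positively.
\end{proof}

\subsection{Surfaces through the test curve}

\begin{prop}\label{surface}
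For each $0<i<e$ there are an irreducible surface $\Sigma_i\subseteq M$ containing $\Gamma$ and a rational number $\lambda_i>0$ such that
\[ h_0^{i-1}\,h_\infty^{e-i-1}\cap\Pi=\lambda_i[\Sigma_i]. \]
\end{prop}
\begin{proof}
The left-hand side is the cap product of $[M]$ with $\mu-2$ divisor classes. Exactly $e$ of these are equal to $h_0$ or $h_\infty$, and the rest are interior. We apply them one at a time, taking the interior classes last. We claim that at each stage the result is a positive multiple of an irreducible variety $W$ containing $\Gamma$. Let $\varphi_k$ be the map corresponding to the next class. By Lemma \ref{bertini}, it suffices to check that
\[ \dim\varphi_k(W)\geq2\qquad\text{and}\qquad\dim\varphi_k^{-1}(\varphi_k(\Gamma))\leq\dim W-2. \]

Suppose first that $k\in\{0,d\}$. At most $e-1\leq n-3$ classes have been applied so far, so $\dim W\geq\mu-n+3$. The fibres of $\varphi_k$ which meet $\Gamma$ have dimension at most $\mu-n$, by Lemma \ref{test}(ii). Since $W$ contains $\Gamma$, it follows that $\dim\varphi_k(W)\geq3$. It also follows that $\varphi_k^{-1}(\varphi_k(\Gamma))$ has dimension at most $\mu-n+1$.

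Now suppose that $0<k<d$. We have $\dim W\geq3$, and $W$ meets $M^\circ$ because it contains $\Gamma$. By Lemma \ref{interior}, the map $\varphi_k|_W$ is birational onto its image and $\varphi_k^{-1}(\varphi_k(\Gamma))=\Gamma$.
\end{proof}

\begin{thm}\label{concave}
The numbers $v_i$ are positive, and $v_i^2>v_{i-1}v_{i+1}$ for $0<i<e$.
\end{thm}
\begin{proof}
Positivity is Lemma \ref{positive}. On the surface $\Sigma_i$ we have
\[ \lambda_i\,h_0^2=v_{i+1},\qquad\lambda_i\,h_0h_\infty=v_i,\qquad\lambda_i\,h_\infty^2=v_{i-1}. \]
By Lemma \ref{hodge} we get $v_i^2\geq v_{i-1}v_{i+1}$, with equality only if $h_\infty$ is numerically a multiple of $h_0$ on $\Sigma_i$. This is impossible, since $\Sigma_i$ contains $\Gamma$ and $h_0\cdot\Gamma=0<h_\infty\cdot\Gamma$.
\end{proof}

\begin{remark}
Take $Y$ a quintic in $\PP^4$ and $f$ a line. Then $M$ is the bijective image of $\PP^4\times\PP^4$, with hyperplane classes $a$ and $b$. Up to a positive constant, $\Pi=\prod_{k=0}^5((5-k)a+kb)$. Pairing this product with $a^2$, $ab$ and $b^2$ gives $3850$, $6725$ and $3850$. The difference $6725-3850=2875$ is the number of lines on a general quintic threefold.
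\end{remark}

\subsection{Rational curves on ample divisors}
We can now prove the main result. Let $S\subseteq Y$ be the union of the rational curves in $Y$ of $L$-degree at most $d$. This is a closed subset.

\begin{thm}\label{main}
Let $X$, $Y$ and $f$ be as in Theorem \ref{thmA}. Then:
\begin{enumerate}
\item[(i)] $S$ is nonempty, and $\dim S\geq n-3-c$;
\item[(ii)] a line bundle $G$ on $X$ which has degree zero on every rational curve in $Y$ satisfies $G\cdot f=0$.
\end{enumerate}
\end{thm}
\begin{proof}
By Lemma \ref{chain}, the locus $Z$ is contained in the union of the two closed sets
\[ Z'=\{\varphi_0=\varphi_d\},\qquad Z''=\varphi_0^{-1}(S)\cap\varphi_d^{-1}(S). \]
Accordingly we write $\Pi=\Pi'+\Pi''$, with $\Pi'$ supported on $Z'$ and $\Pi''$ supported on $Z''$. Suppose that (i) fails, so that $S$ is empty or has dimension at most $e-2$. Then $h_0^{e-1}$ and $h_\infty^{e-1}$ both annihilate $\Pi''$, while $h_0-h_\infty$ annihilates $\Pi'$. Therefore
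\begin{align*}
v_e-v_{e-1}&=h_0^{e-1}(h_0-h_\infty)\cdot\Pi=0,\\
v_1-v_0&=h_\infty^{e-1}(h_0-h_\infty)\cdot\Pi=0.
\end{align*}
But $e\geq2$, so Theorem \ref{concave} gives $v_1/v_0>v_e/v_{e-1}$. This contradiction proves (i).

For (ii), consider any family of two-pointed stable maps of genus zero to $Y$. The pull-back of $G$ has degree zero on every component of every fibre, so it is pulled back from the base. Its restrictions to the two markings are thus isomorphic. By properness of the space of stable maps, $G\boxtimes G^{-1}$ is numerically trivial on the closed subset of $Y\times Y$ consisting of pairs joined by such a map of degree at most $d$. It is also trivial on the diagonal. By Lemma \ref{chain}, the class $D=\varphi_0^*G-\varphi_d^*G$ is numerically trivial on $Z$.

The class of the surface $\Sigma_1$ is represented by a cycle supported on $Z$. Hence $D^2=D\cdot h_0=0$ on $\Sigma_1$, while $h_0^2>0$ there. By Lemma \ref{hodge}, $D$ is numerically trivial on $\Sigma_1$, and so $D\cdot\Gamma=0$. By Lemma \ref{test}(ii) this says that $G\cdot f=0$.
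\end{proof}

\begin{remark}\label{sharp}
Let $X=\PP^1\times A$, where $A$ is an abelian variety of dimension $n-1$ with a very ample bundle $N$. Let $Y$ be a general member of $|\OO(m)\boxtimes N|$ with $m\geq2$, and let $f$ be a fibre of $X\to A$, so that $c=m-2$. The rational curves in $Y$ are the fibres over the common zeros of $m+1$ general sections of $N$. They sweep out a locus of dimension exactly $n-3-c$ if $c\leq n-4$, and there are none if $c=n-3$. The hypothesis is also sharp for $\PP^n$ with $n\geq4$: a very general hypersurface of degree $2n-2$ contains no rational curve \cite{Vo}.
\end{remark}

\section{Calabi--Yau hypersurfaces}\label{sec:CY}
We use the language and basic results of the minimal model program \cite{KM}, together with the following four theorems.
\begin{enumerate}
\item[(a)] Every klt Fano variety has a free rational curve in its smooth locus \cite[Theorem 1.1]{Xu}; see also \cite[Corollary 6.2]{CT}. For Fano manifolds this goes back to Mori; see \cite{Ko}.
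\item[(b)] Every projective K3 surface contains a rational curve \cite{MM}.
\item[(c)] A Calabi--Yau manifold which has a morphism onto a projective variety, with general fibre a curve of genus one, contains a rational curve \cite{DFM}.
\item[(d)] If $(W,\Delta)$ is a projective klt pair, then every rational map from $W$ to a projective manifold without rational curves is a morphism \cite{HM}.
\end{enumerate}

\subsection{Fano ambient spaces}

\begin{thm}\label{fano}
Let $X$ be a klt Fano variety of dimension $n\geq4$ and let $Y\in|-K_X|$. Then the rational curves in $Y$ sweep out a locus of codimension at most $2$ in $Y$. If $X$ is smooth, their classes span $\mathrm H_2(Y,\QQ)$.
\end{thm}
\begin{proof}
By (a) there is a free curve in $X_\reg$, and every such curve has $c=0$. The first claim is therefore Theorem \ref{main}(i).

Suppose that $X$ is smooth. The Lefschetz hyperplane theorem and Kodaira vanishing give $\mathrm H_2(Y,\QQ)\cong\mathrm H_2(X,\QQ)=N_1(X)_\QQ$. By the cone theorem, this space is spanned by the rational curves in $X$. Since $X$ is rationally connected, any rational curve can be smoothed to a free curve after attaching sufficiently many general very free curves \cite[II.7, IV.3]{Ko}, \cite[\S2]{GHS}. So the free curves already span $N_1(X)_\QQ$. By Theorem \ref{main}(ii), a line bundle on $X$ of degree zero on all rational curves in $Y$ is then numerically trivial. This is the second claim.
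\end{proof}

\begin{remark}
The theorem covers complete intersections $Y_1\cap\cdots\cap Y_k$ of dimension at least three, where the $Y_i$ are ample divisors on a Fano manifold with $\sum Y_i\sim-K_X$, provided that $Y_1\cap\cdots\cap Y_{k-1}$ is klt. Indeed, this last variety is Fano and $Y_k$ cuts out an anticanonical divisor on it.
\end{remark}

\subsection{Double covers}
The next result handles the conic bundles which will be produced by the minimal model program.

\begin{prop}\label{involution}
Let $Y$ be a Calabi--Yau manifold with a nontrivial involution $\iota$ which fixes a divisor pointwise. Then $Y$ contains a rational curve.
\end{prop}
\begin{proof}
Suppose not. Let $\pi\colon Y\to W=Y/\iota$ be the quotient and let $B\neq0$ be its branch divisor. Then $W$ is $\QQ$-factorial and klt, and $K_W\equiv-\frac12B$ is not nef. Let $q\colon W\to T$ be the contraction of a $K_W$-negative extremal ray.

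If $q$ were birational, the Stein factorisation of $q\circ\pi$ would give a birational morphism $Y\to Y_1$ which contracts a curve. Since $K_Y\sim0$, this morphism would be crepant and $Y_1$ would be canonical. By (d) its inverse would be a morphism, which is absurd. Hence $q$ is of fibre type. Its general fibre $F$ is a klt Fano variety of positive dimension, and $Y_F=\pi^{-1}(F)$ is smooth with trivial canonical bundle.

Let $\omega$ be a volume form on $Y$. Looking along the fixed divisor, we see that $\iota^*\omega=-\omega$. Multiplication by $\omega$ thus identifies anti-invariant functions with invariant top forms, so $\pi_*\OO_Y=\OO_W\oplus\OO_W(K_W)$. Restricting to the general fibre gives
\[ Y_F=\Spec_F\big(\OO_F\oplus\OO_F(K_F)\big), \]
with multiplication defined by some $b\in\mathrm H^0(F,-2K_F)$. In particular $Y_F$ is connected.

If $\dim F=1$ we contradict (c). If $\dim F=2$, then $\mathrm H^1(\OO_F)=\mathrm H^1(K_F)=0$ by Kawamata--Viehweg vanishing and Serre duality. So $Y_F$ is a K3 surface, and we contradict (b).

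Suppose finally that $\dim F\geq3$. Let $R=\bigoplus_{j\geq0}\mathrm H^0(F,-jK_F)$ and form the projective cone $X=\Proj R[w]$, where $w$ has degree one. This is a normal projective variety of dimension at least $4$. The complement of its vertex is $\Spec_F\bigoplus_{j\geq0}\OO_F(jK_F)$, and the equation $w^2=b$ embeds $Y_F$ in $X$ as an ample $\QQ$-Cartier divisor. Over $F_\reg$, the complement of the vertex is the total space of the line bundle $-K_F$. On this total space $K_X$ and $Y_F$ are linearly equivalent to the pull-backs of $2K_F$ and $-2K_F$.

By (a) there is a free curve in $F_\reg$. We place it in the zero section, along which $T_X=T_F\oplus\OO_F(-K_F)$. It is then a free curve in $X_\reg$ on which $K_X+Y_F$ has degree zero. Theorem \ref{main} produces a rational curve in $Y_F$, a contradiction.
\end{proof}

\subsection{Rationally connected ambient spaces}

\begin{thm}\label{rc}
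Let $X$ be a rationally connected projective manifold and let $Y\in|-K_X|$ be a Calabi--Yau manifold. Then $Y$ contains a rational curve.
\end{thm}
\begin{proof}
Suppose not. Since $K_X$ is not pseudoeffective, there is a $K_X$-minimal model program $X\dashrightarrow X'$ ending in a Mori fibre space $p\colon X'\to T$ \cite[Corollary 1.3.3]{BCHM}. The transform of $Y$ is positive on the extremal ray at each step, so it is never contracted. Let $Y'\in|-K_{X'}|$ be its final transform.

We first show that $Y'\cong Y$. The pairs $(X,Y)$ and $(X',Y')$ have the same discrepancies, because $K_X+Y\sim0$. Thus $(X',Y')$ is plt. By adjunction $Y'$ is normal, and there is an effective divisor $\Delta$ such that $(Y',\Delta)$ is klt and $K_{Y'}+\Delta\sim_\QQ0$. By (d) the birational map $Y'\dashrightarrow Y$ is a morphism. As $Y$ is smooth with $K_Y\sim0$, we have $K_{Y'}\sim E$ for an effective divisor $E$ whose support is the whole exceptional locus. Then $E+\Delta\sim_\QQ0$ forces $E=0$, as required.

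Let $F$ be a general fibre of $p$, which is a klt Fano variety. The divisor $Y'$ is $p$-ample, and $Y_F=Y'\cap F$ belongs to $|-K_F|$. Being a general fibre of $Y\to T$, it is smooth with trivial canonical bundle. It is connected if $\dim F\geq2$, since it is ample.

If $\dim F\geq4$ we contradict Theorem \ref{fano}. If $\dim F=3$, the exact sequence
\[ 0\to\OO_F(K_F)\to\OO_F\to\OO_{Y_F}\to0 \]
and the vanishing of $\mathrm H^1(\OO_F)\cong\mathrm H^2(K_F)^\vee$ show that $\mathrm H^1(\OO_{Y_F})=0$. So $Y_F$ is a K3 surface, and we contradict (b). If $\dim F=2$ we contradict (c).

It remains to treat $F=\PP^1$. In this case $Y\to T$ is generically finite of degree two. By (d) the covering involution $\iota$ is an automorphism of $Y$. The quotient $Y/\iota$ is birational to $T$, so it is rationally connected. If $\iota$ fixed no divisor, then $Y/\iota$ would have numerically trivial canonical class, and canonical singularities by the Reid--Tai criterion. Such a variety is not uniruled. Hence $\iota$ fixes a divisor, and we contradict Proposition \ref{involution}.
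\end{proof}

\appendix
\section{Intersection-theoretic lemmas}\label{app}
Both lemmas are standard. We include proofs because we apply them to singular varieties.

\begin{applem}\label{bertini}
Let $W$ be an irreducible projective variety, $\varphi\colon W\to\PP^N$ a morphism and $\Gamma\subseteq W$ a closed subset. Suppose that $\dim\varphi(W)\geq2$ and that $B=\varphi^{-1}(\varphi(\Gamma))$ has codimension at least two in $W$. Then there is an irreducible divisor $W'\subseteq W$ containing $\Gamma$, such that $\varphi^*c_1(\OO(1))\cap[W]$ is a positive rational multiple of $[W']$.
\end{applem}
\begin{proof}
For $a\gg0$, the forms of degree $a$ vanishing on $\varphi(\Gamma)$ define an embedding of $\PP^N\setminus\varphi(\Gamma)$. The induced morphism on $W\setminus B$ therefore has image of dimension at least two. Let $W'\supseteq B$ be the zero set in $W$ of a general such form. By Bertini's theorem \cite[Th\'eor\`eme 6.3]{Jo}, $W'\setminus B$ is irreducible. Every component of $W'$ has codimension one, so none is contained in $B$. Hence $W'$ is irreducible, and it is the support of an effective Cartier divisor in $|\varphi^*\OO(a)|$.
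\end{proof}

\begin{applem}\label{hodge}
Let $\Sigma$ be an irreducible projective surface, and let $h$ and $D$ be $\QQ$-Cartier classes with $h^2>0$. Then $(h\cdot D)^2\geq h^2\,D^2$. If equality holds, then $D$ is numerically equivalent to $\frac{h\cdot D}{h^2}\,h$.
\end{applem}
\begin{proof}
Apply the Hodge index theorem on a resolution of $\Sigma$. Intersection numbers are unchanged by pull-back, and every curve in $\Sigma$ is the image of a curve in the resolution.
\end{proof}

\end{document}
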